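\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corr}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{{\mathbb R}}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\Prob}{{\mathbb P}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Yau's conjecture for almost every metric]{Concerning Yau's conjecture on nodal sets for almost every metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the sharp upper bound $|Z_\la|\le C\la$ for the nodal sets of all eigenfunctions of almost every metric on a compact manifold of any dimension. The bound holds for a prevalent set of $C^k$ metrics in each conformal class, for every $k\ge1$. It also holds almost surely for suitable random $C^\infty$ perturbations of any smooth metric, and together with Logunov's lower bound this gives Yau's conjecture for these metrics. The main step is a doubling estimate at nearly the scale of the wavelength. For random $C^k$ metrics it replaces the exponent $\la$ of Donnelly and Fefferman by $\log\la$.
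\end{abstract}

\maketitle

\section{Introduction}

Our aim is to prove that Yau's conjecture on the size of nodal sets holds with probability one when a metric is multiplied by a suitable random conformal factor. Nothing is assumed about the dimension, the curvature or the geodesic flow, and the conclusion applies to every eigenfunction.

Let $M$ be a compact connected manifold without boundary, of dimension $n\ge2$. For a metric $g$ on $M$ we consider real-valued solutions of
$$(\Delta_g+\la^2)e_\la=0,\qquad \int_M e_\la^2\,dV_g=1,\qquad \la>0.$$
We write $Z_\la=\{e_\la=0\}$, and $|Z_\la|$ for its $(n-1)$-dimensional Hausdorff measure. Yau~\cite{Yau} conjectured that if $g$ is smooth then
\begin{equation}\label{yau}
c\la\le|Z_\la|\le C\la.
\end{equation}
Donnelly and Fefferman~\cite{DF} proved this for real analytic metrics. For smooth metrics, lower bounds were obtained by Colding and Minicozzi~\cite{CM} and by Sogge and Zelditch~\cite{SZ}. Blair and Sogge~\cite{BS} improved them by a power of $\log\la$ in nonpositive curvature, using their estimates for the concentration of eigenfunctions near geodesics. The lower bound in \eqref{yau} was then proved in general by Logunov~\cite{Lo2}.

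The upper bound has been more difficult. Hardt and Simon~\cite{HS} proved $|Z_\la|\le C\la^{C\la}$, and Logunov~\cite{Lo1} proved $|Z_\la|\le C\la^{\alpha}$ with $\alpha=\alpha(n)>1$. For surfaces, the exponent $3/2$ of \cite{DF2} and \cite{Dong} was lowered slightly in \cite{LM2}.

To describe our random metrics, fix an auxiliary smooth metric on $M$, with distance $d$ and balls $B(x,r)$. Fix also $\chi\in C^\infty(\R;[0,1])$ which equals $1$ on $(-\infty,1]$ and vanishes on $[2,\infty)$. Choose $i_0\ge1$ so that $2^{2-i_0}$ is less than the injectivity radius. For $i\ge i_0$ let $Y_i$ be a maximal $2^{-i}$-separated subset of $M$, and put $\chi_{i,y}(x)=\chi(2^id(x,y))$. Let $(k_i)_{i\ge1}$ be a nondecreasing sequence of positive integers with $k_{2i}\le2k_i$. We set
\begin{equation}\label{model}
g=e^{2\varphi}g_0,\qquad \varphi=\sum_{i\ge i_0}\ \sum_{y\in Y_i}2^{-i(k_i+1)}\,\xi_{i,y}\,\chi_{i,y},
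\end{equation}
where the $\xi_{i,y}$ are independent and have a common smooth density supported in $[-1,1]$. If $k_i\equiv k$, the series converges in $C^k$. If $k_i\to\infty$, it converges in $C^\infty$. Finally, let
\begin{equation}\label{L}
\kappa(\la)=k_J,\quad\text{where } J=\lceil\tfrac1{10}\log_2\la\rceil,\qquad\text{and}\quad L(\la)=\kappa(\la)\log\la.
\end{equation}
Our main result is the following.

\begin{theorem}\label{main}
Let $g$ be given by \eqref{model}.

{\rm(a)} Suppose that $g_0$ is a $C^1$ metric. There is a constant $C$ such that, almost surely, every eigenfunction with $\la$ sufficiently large satisfies
\begin{equation}\label{maina}
|Z_\la\cap B(x,r)|\le e^{C\kappa(\la)}\la r^n,\qquad x\in M,\quad r\ge L(\la)/\la.
\end{equation}
In particular, if $k_i$ is constant then $|Z_\la|=O(\la)$ almost surely.

{\rm(b)} Suppose that $g_0$ is smooth and that $k_i\to\infty$ slowly enough, depending on $g_0$. There is a constant $C$ such that, almost surely, every eigenfunction with $\la$ sufficiently large satisfies
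\begin{equation}\label{mainb}
|Z_\la\cap B(x,r)|\le C\la r^n,\qquad x\in M,\quad r\ge L(\la)/\la.
\end{equation}
Consequently, the smooth metric $g$ almost surely satisfies Yau's conjecture \eqref{yau}.
\end{theorem}

The last assertion uses \cite{Lo2} for the lower bound. The local estimate \eqref{mainb} is stronger than what analyticity gives. For example, the highest weight spherical harmonics on $S^2$ have nodal length comparable to $\la r$ in the ball of radius $r$ about a pole. The series in \eqref{model} may be multiplied by any positive constant without affecting the proofs. Hence, when $k_1\ge2$, the theorem applies within the open set of negatively curved metrics, near any given one.

We deduce Theorem~\ref{main} from an estimate on the local growth of eigenfunctions.

\begin{theorem}\label{doubling}
Let $g_0$ be a $C^1$ metric, let $g$ be given by \eqref{model}, and fix $R\ge2$. There is a constant $C$ such that the following holds almost surely for all sufficiently large eigenvalues $\la^2$. The eigenvalue is simple, its distance to the other eigenvalues is at least $e^{-CL(\la)}$, and
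\begin{equation}\label{dbl}
\sup_{B(x,Rr)}|e_\la|\le e^{CL(\la)}\sup_{B(x,r)}|e_\la|,\qquad x\in M,\quad r=L(\la)/\la.
\end{equation}
\end{theorem}

For general metrics, the exponent in \eqref{dbl} is $C\la$ by \cite{DF}, and the sphere shows that this cannot be improved. The reason for the gain is that a small bump in the metric scatters the eigenfunction. Suppose that $e_\la$ is far larger at a point $y$ than it is on a nearby ball. Changing the height of the bump at $y$ produces a scattered wave, and unique continuation shows that this wave reaches the ball. So $e_\la$ can stay very small there only for a tiny set of heights. Once \eqref{dbl} is known, the metric is close enough to an analytic one, on balls of radius $L(\la)/\la$, for the analytic theory to be used.

Before turning to the proofs we give two corollaries. Recall from \cite{Chr} and \cite{HSY} that a subset of a complete metric linear space is \emph{prevalent} if its complement lies in a Borel set all of whose translates are null for one compactly supported probability measure. This is the usual meaning of ``almost every'' in infinite dimensions.

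\begin{corr}\label{prev}
If $1\le k<\infty$ and $g_0$ is a $C^k$ metric, the set of $f\in C^k(M)$ for which $e^{2f}g_0$ satisfies $|Z_\la|=O(\la)$ is prevalent. If $g_0$ is smooth and $\omega$ is any function increasing to infinity, the set of $f\in C^\infty(M)$ for which $e^{2f}g_0$ satisfies $|Z_\la|=O(\la\,\omega(\la))$ is prevalent.
\end{corr}

To see this, note that the law of $\varphi$ is compactly supported and does not depend on $g_0$. We may therefore apply the theorems with $e^{2f}g_0$ in place of $g_0$. In the first case take $k_i\equiv k$, and in the second let $k_i\to\infty$ so slowly that $\kappa(\la)=o(\log\omega(\la))$. The metrics which satisfy the conclusion of Theorem~\ref{doubling} with some constant form a Borel set, and the deduction of \eqref{maina} from that conclusion is deterministic.

\begin{corr}
If $g_0$ is $C^1$ and $k_i$ is constant then, almost surely, the order of vanishing of $e_\la$ is $O(\log\la)$ uniformly on $M$.
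\end{corr}

This follows from \eqref{dbl} and the doubling property (T1) recalled in the next section.

We should be clear about the limits of these results. We make no claim about \eqref{yau} for every smooth metric. Also, the measure in part (b) of Theorem~\ref{main} depends on $g_0$. With a single measure for all smooth $g_0$, we obtain the conjectured bound only up to the arbitrarily slow factor in Corollary~\ref{prev}.

Several earlier works are related to ours. Hezari improved Logunov's upper bound for Gevrey and quasianalytic metrics~\cite{He2}, and gained a power of $\log\la$ along a density one subsequence in negative curvature~\cite{He1}. The sharp upper bound for Dirichlet eigenfunctions of $C^1$ Euclidean domains is proved in \cite{LMNN}. The scheme in Section~4 compares a solution with a simpler one and absorbs an exceptional set into the quantity being estimated. It follows Han, Hardt and Lin~\cite{HHL}, and versions of it appear in \cite{LS} and \cite{LMNN}.

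Generic simplicity of the spectrum goes back to Uhlenbeck~\cite{Uh}, and the conformal first variation that we use in Section~5 goes back to Bleecker and Wilson~\cite{BW}. Level spacing estimates for random Schr\"odinger operators in the continuum are proved in \cite{DE}. Random perturbations were used by Ingremeau and Vogel~\cite{IV} to improve sup-norm bounds, and prevalence results for the length spectrum are in \cite{DK}. There is also a large literature on nodal sets of random linear combinations of eigenfunctions of a fixed metric (see, e.g., \cite{ST}). Here it is the metric that is random, and the functions are true eigenfunctions.

\section{Some reductions and tools}

The functions $\varphi$ in \eqref{model} lie in a bounded subset of $C^1(M)$. So our metrics are uniformly Lipschitz and uniformly equivalent to $g_0$, and none of the constants below depends on the random variables.

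Let $0=E_0<E_1\le E_2\le\cdots$ be the eigenvalues of $-\Delta_g$, and let $u_0,u_1,\dots$ be real orthonormal eigenfunctions. By the min-max principle, $E_j\approx j^{2/n}$. In proving Theorem~\ref{doubling} we fix a large index $j$ and write
$$\la=j^{1/n},\qquad L=L(\la).$$
These numbers are not random. They are comparable to $\sqrt{E_j}$ and $L(\sqrt{E_j})$, respectively. Since $k_{2i}\le2k_i$, we have $\log\la\le L\le C(\log\la)^2$, and every fixed power of $\la$ is at most $e^{CL}$. Interior estimates on balls of radius $\la^{-1}$ (see \cite[Chapter 8]{GT}) show that $u=u_j$ and $u=u_{j+1}$ satisfy
\begin{equation}\label{ell}
\|u\|_\infty+\la^{-1}\|\nabla u\|_\infty+\la^{-3/2}\|\nabla u\|_{C^{1/2}}\le C\la^{n/2}.
\end{equation}

For a given $j$ we use only one generation of the bumps in \eqref{model}. Let $i=\lceil(2n+8)\log_2\la\rceil$, and put
$$\rho=2^{-i},\qquad Y=Y_i,\qquad\chi_y=\chi_{i,y},\qquad a=2^{-i(k_i+1)}.$$
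Then
\begin{equation}\label{par}
\rho\approx\la^{-2n-8},\qquad\#Y\le\la^C,\qquad a\ge e^{-CL}.
\end{equation}
The coefficient $t=a\xi_{i,y}$ of $\chi_y$ has a density $a^{-1}p(t/a)$, where $p$ is a fixed smooth function supported in $[-1,1]$. Increasing $t$ by $\tau$ replaces $g$ by $e^{2\tau\chi_y}g$. The Dirichlet form and the inner product of the new metric are
\begin{equation}\label{forms}
D_\tau(f,h)=\int e^{(n-2)\tau\chi_y}\langle\nabla f,\nabla h\rangle_g\,dV_g,\qquad
I_\tau(f,h)=\int e^{n\tau\chi_y}fh\,dV_g.
\end{equation}

If $(\Delta_g+E)u=0$, then $w(x,s)=u(x)e^{s\sqrt E}$ is harmonic on $M\times\R$. In local coordinates it solves
\begin{equation}\label{div}
\dv(A\nabla w)=0,\qquad A=\sqrt{\det g}\ \begin{pmatrix}g^{-1}&0\\0&1\end{pmatrix}.
\end{equation}
We therefore recall some facts about equations $\dv(A\nabla w)=0$ in $\R^m$, $m=n+1$. In them $B$ is a Euclidean ball, and $A$ is real and symmetric, with $\Lambda^{-1}\le A\le\Lambda$ and Lipschitz constant at most $\Lambda/\rad B$. The solution $w$ is nonzero, $N\ge1$, and the constants depend on $m$ and $\Lambda$. Zero sets in $\R^m$ are measured by $(m-1)$-dimensional Hausdorff measure.

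\smallskip
\noindent(T1) \emph{Three balls and doubling} (\cite{GL}, \cite{Lin}). If $w$ is a solution in $4B$, then
$$\sup_{2B}|w|\le C\big(\sup_B|w|\big)^\theta\big(\sup_{4B}|w|\big)^{1-\theta}$$
for some fixed $0<\theta<1$. If $w$ is a solution in $32B$ and $\sup_{32B}|w|\le e^N\sup_B|w|$, then the following holds with $CN$ in place of $N$:
\begin{equation}\label{DN}
\sup_{2b}|w|\le e^N\sup_b|w|\quad\text{for every ball $b$ with }2b\subset8B.
\end{equation}
A consequence for eigenfunctions is the bound of \cite{DF},
\begin{equation}\label{DFd}
\sup_{B(x,2s)}|u_j|\le e^{C\la}\sup_{B(x,s)}|u_j|,\qquad x\in M,\quad s>0.
\end{equation}

\noindent(T2) \emph{Finiteness} (\cite{HS}, \cite{HL}). If \eqref{DN} holds, then $|\{w=0\}\cap B|\le C(N)(\rad B)^{m-1}$.

\smallskip
\noindent(T3) \emph{Analytic coefficients} (\cite{DF}, \cite{Lin}). Suppose that $A$ extends holomorphically, with $|A|\le\Lambda$, to the ball in $\mathbb C^m$ having the same center and radius as $32B$. If $w$ is a solution in $3B$ and $\sup_{3B}|w|\le e^N\sup_B|w|$, then
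$$|\{w=0\}\cap2B|\le CN(\rad B)^{m-1}.$$

\noindent(T4) \emph{Propagation of smallness for gradients} (Logunov and Malinnikova~\cite[Theorem 5.1]{LM}). Let $\rad B=1$ and $\beta>0$. Suppose that $\Sigma\subset B$ cannot be covered by balls whose radii satisfy $\sum r_\nu^{m-1}\le\beta$. Then every solution in $2B$ satisfies
$$\sup_B|\nabla w|\le C_\beta\big(\sup_\Sigma|\nabla w|\big)^{\theta_\beta}\big(\sup_{2B}|\nabla w|\big)^{1-\theta_\beta},$$
where $C_\beta$ and $\theta_\beta\in(0,1)$ do not depend on $\Sigma$. The theorem in \cite{LM} even allows an exponent slightly less than $m-1$.

\smallskip
We need two further tools. The first is deterministic. It says that the linear bound in (T3) survives a perturbation of the coefficients, provided that the perturbation is bounded by a fixed power of the reciprocal of the doubling constant.

\begin{proposition}[{\bf Nearly analytic equations}]\label{near}
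Let $A$ be as above on $32B$. Suppose that there is a real symmetric $A_0$ which extends holomorphically, with $|A_0|\le2\Lambda$, to the complex ball having the same center and radius as $32B$, and that
\begin{equation}\label{close}
|A-A_0|\le e^{-N_1}\quad\text{on }32B,
\end{equation}
where $N_1$ is larger than a constant depending on $m$ and $\Lambda$. Let $K\ge1$, and let $w\ne0$ solve $\dv(A\nabla w)=0$ in $32B$, with $\sup_{32B}|w|\le e^{KN_1}\sup_B|w|$. Then
$$|\{w=0\}\cap B|\le e^{CK}N_1(\rad B)^{m-1}.$$
\end{proposition}

The second will let us control the change in an eigenfunction when one of the random variables moves.

\begin{proposition}[{\bf Level spacing}]\label{gap}
For large $j$ and all $\e>0$,
$$\Prob\big(E_{j+1}-E_j\le\e\big)\le e^{CL}\e.$$
\end{proposition}

\section{The main argument}

The two propositions are proved in Sections 4 and 5. Here we use them to prove first Theorem~\ref{doubling} and then Theorem~\ref{main}.

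By Proposition~\ref{gap} there is a $C_0$ such that, outside an event of probability at most $j^{-2}$,
\begin{equation}\label{iso}
|E_l-E_j|\ge\gamma:=e^{-C_0L}\qquad\text{for all }l\ne j.
\end{equation}
Let $r=cL/\la$, with $c$ so small that $r\le L(\sqrt{E_j})/\sqrt{E_j}$ for all values of the random variables. The two radii are comparable. After enlarging $R$, it therefore suffices to find a constant $K$ for which the event that \eqref{iso} holds and
\begin{equation}\label{fail}
\sup_{B(x,Rr)}|u_j|>e^{(K+1)L}\sup_{B(x,r)}|u_j|\quad\text{for some }x\in M
\end{equation}
has probability $O(j^{-2})$. The Borel--Cantelli lemma then gives Theorem~\ref{doubling}. Until $K\ge1$ is chosen, all constants will be independent of it.

We first replace \eqref{fail} by a statement about two points of $Y$. For $y,z\in Y$ with $d(y,z)\le3Rr$, let $\mathcal E(y,z)$ be the event that \eqref{iso} holds, that $u_j(y)\ne0$, and that
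\begin{gather}
|\nabla u_j|\le\la^4|u_j(y)|\quad\text{on }B(y,2\rho),\label{reg}\\
|u_j|\le e^{-KL}|u_j(y)|\quad\text{on }B(z,r/2).\label{dark}
\end{gather}
We claim that \eqref{iso} and \eqref{fail} imply that one of these events occurs.

Consider the concentric balls $B(x,Rr+l\la^{-3})$, $l=0,1,\dots$, which are contained in $B(x,2Rr)$. There are at least $c\la^2$ of them. By \eqref{DFd}, there are two consecutive ones for which the suprema of $|u_j|$ differ by a factor of at most $2$. Let $y'$ be a point where $|u_j|$ attains its maximum on the closure of the smaller one. Then $|u_j|\le2|u_j(y')|$ on $B(y',\la^{-3})$, and so $|\nabla u_j|\le C\la^3|u_j(y')|$ on $B(y',\la^{-3}/2)$. Choose $y,z\in Y$ within distance $\rho$ of $y'$ and $x$, respectively. Then
$$|u_j(y)|\ge\tfrac12|u_j(y')|\ge\tfrac12\sup_{B(x,Rr)}|u_j|,$$
and \eqref{reg} and \eqref{dark} follow. This proves the claim.

Now fix $y$ and $z$, and freeze all the random variables except the coefficient $t\in[-a,a]$ of $\chi_y$. The heart of the proof is the following lemma.

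\begin{lemma}\label{key}
There are constants $C_1$ and $C_2$ with the following property. If $\mathcal E(y,z)$ holds for two values $t$ and $t+\tau$ of the coefficient, and $|\tau|\le e^{-C_1L}$, then $|\tau|\le e^{(C_2-K)L}$.
\end{lemma}

Assume the lemma for the moment. Divide $[-a,a]$ into at most $1+2ae^{C_1L}$ intervals of length at most $e^{-C_1L}$. In each of them, the values of $t$ for which $\mathcal E(y,z)$ holds form a set of diameter at most $e^{(C_2-K)L}$. The density of $t$ is $O(1/a)$, so \eqref{par} and Fubini's theorem give $\Prob(\mathcal E(y,z))\le e^{(C-K)L}$. There are at most $\la^C$ pairs $(y,z)$, and $e^{-2nL}\le j^{-2}$. Taking $K$ large therefore proves Theorem~\ref{doubling}.

\begin{proof}[Proof of Lemma~\ref{key}]
We may assume that $\tau\neq0$. Let $g$ be the metric at the parameter $t$, and define $D_\tau$ and $I_\tau$ by \eqref{forms}. Let $(E,u)$ and $(\tilde E,\tilde u)$ be the $j$th normalized eigenpairs at $t$ and at $t+\tau$. Put
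$$\mu=|\tilde u(y)|,\qquad b=I_0(\tilde u,u),\qquad v=\tilde u-bu.$$
We shall bound the scattered wave $v$ from above, use this to show that it is very small on an annulus about $y$, and then show that it cannot be too small there.

\smallskip
\emph{The size of $v$.} Define
$$S(h)=\int\Big[\big(e^{(n-2)\tau\chi_y}-1\big)\langle\nabla\tilde u,\nabla h\rangle_g-\tilde E\big(e^{n\tau\chi_y}-1\big)\tilde uh\Big]\,dV_g.$$
The equation for $\tilde u$ says that $(D_0-\tilde EI_0)(\tilde u,h)=-S(h)$ for all $h\in H^1(M)$. Taking $h=u$ gives $b(E-\tilde E)=-S(u)$. Hence
\begin{equation}\label{veq}
(D_0-\tilde EI_0)(v,h)=-S(h)+S(u)\,I_0(u,h).
\end{equation}
By \eqref{reg} for $\tilde u$, on the support of $\chi_y$ we have $|\nabla\tilde u|\le\la^4\mu$ and $|\tilde u-\tilde u(y)|\le\mu/2$. Thus the coefficients of $\nabla h$ and $h$ in $S(h)$ are bounded by $C\la^4|\tau|\mu$. In particular,
\begin{equation}\label{Sb}
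\|S\|_{H^{-1}}\le C\la^4|\tau|\mu,\qquad|b(E-\tilde E)|=|S(u)|\le C\la^5|\tau|\mu.
\end{equation}
It is essential that these bounds contain the local size $\mu$ of the eigenfunction, which may be exponentially small in $\la$.

The min-max principle gives $|E-\tilde E|\le C\la^2|\tau|$, which is at most $\gamma/2$ if $C_1$ is large. By \eqref{iso}, we then have $|E_l-\tilde E|\ge c\gamma\la^{-2}(1+E_l)$ for all $l\ne j$, where the $E_l$ are the eigenvalues of $g$. Since $v$ is orthogonal to $u$, taking $h=u_l$ in \eqref{veq} shows that
$$\|v\|_2^2=\sum_{l\ne j}\frac{S(u_l)^2}{(E_l-\tilde E)^2}\le C\gamma^{-2}\la^4\|S\|_{H^{-1}}^2.$$
Equation \eqref{veq} has a right side of the form $\dv F+F_0$, where $F$ and $F_0$ are bounded by $\la^C|\tau|\mu$. The local maximum principle on balls of radius $\la^{-1}$ (\cite[Theorem 8.17]{GT}) now yields
\begin{equation}\label{vsup}
\|v\|_\infty\le e^{CL}|\tau|\mu.
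\end{equation}
We fix $C_1$ so large that the right side is at most $\mu$. Then $|bu(y)|\le2\mu$.

\smallskip
\emph{Smallness on an annulus.} Let
$$W(x,s)=\tilde u(x)e^{s\sqrt{\tilde E}}-b\,u(x)e^{s\sqrt E}
=v(x)e^{s\sqrt{\tilde E}}+b\,u(x)\big(e^{s\sqrt{\tilde E}}-e^{s\sqrt E}\big).$$
The two metrics agree off $\supp\chi_y$, so $W$ is harmonic for $g+ds^2$ in the connected region
$$\Omega=\{x:\ r/8<d(x,y)<5Rr\}\times(-r,r).$$
Recall that $\la r\le L$. The second formula for $W$, together with \eqref{ell}, \eqref{Sb} and \eqref{vsup}, gives
$$|W|\le e^{CL}|\tau|\mu\quad\text{on }\Omega.$$
The first formula, together with \eqref{dark} for both $u$ and $\tilde u$, gives
$$|W|\le e^{(C-K)L}\mu\quad\text{on }B(z,r/4)\times(-r,r).$$
By \eqref{dark} we have $y\notin B(z,r/2)$, so the last set lies in $\Omega$. Apply the three balls inequality along a chain consisting of a bounded number of balls in $\Omega$ of radius comparable to $r$, and then use the interior gradient estimate. Since $W(x,0)=v(x)$, we find that for some fixed $0<\theta<1$,
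\begin{equation}\label{ann}
|v|+|\nabla v|\le e^{(C-\theta K)L}|\tau|^{1-\theta}\mu\qquad\text{if }r/2\le d(x,y)\le r.
\end{equation}
The same argument applies to $u(x)e^{s\sqrt E}$, which is harmonic everywhere. Using \eqref{ell} and \eqref{dark}, and decreasing $\theta$ if necessary, we get
\begin{equation}\label{usmall}
|u|\le e^{(C-\theta K)L}\quad\text{on }B(y,r).
\end{equation}

\smallskip
\emph{The lower bound.} We shall construct below a real function $\psi$ on $B(y,r)$ such that
\begin{equation}\label{psi}
(\Delta_g+\tilde E)\psi=0,\qquad\psi(y)=1,\qquad\nabla\psi(y)=0,\qquad\|\psi\|_{C^{1,1/2}}\le\la^2.
\end{equation}
Let $\eta\in C_0^\infty(B(y,r);[0,1])$ equal $1$ on $B(y,r/2)$, with $|\nabla\eta|\le C/r$. Take $h=\eta\psi$ in \eqref{veq}, and subtract the equation for $\psi$ tested against $\eta v$. The result is
$$S(\psi)=S(u)\,I_0(u,\eta\psi)-\int\langle\psi\nabla v-v\nabla\psi,\nabla\eta\rangle_g\,dV_g.$$
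By \eqref{Sb}, \eqref{ann} and \eqref{usmall}, it follows that
\begin{equation}\label{Sup}
|S(\psi)|\le e^{(C-\theta K)L}|\tau|^{1-\theta}\mu.
\end{equation}

On the other hand, on $\supp\chi_y$ we have $\psi\ge1/2$ and $|\nabla\psi|\le C\la^2\rho^{1/2}$, while $\tilde u$ has constant sign and $|\tilde u|\ge\mu/2$. So the second term in the definition of $S(\psi)$ has absolute value at least $c\la^2|\tau|\mu\rho^n$. The first term is $O(\la^6\rho^{1/2}|\tau|\mu\rho^n)$, which is much smaller because $\rho\le\la^{-12}$. Therefore $|S(\psi)|\ge c|\tau|\mu\rho^n$. Comparing this with \eqref{Sup} gives $|\tau|^\theta\le e^{(C-\theta K)L}$, which is the assertion of the lemma.

It remains to construct $\psi$. Choose coordinates centered at $y$ in which $g(y)$ is the identity, and dilate them by $\sqrt{\tilde E}$. The equation becomes
$$(\Delta+1)\psi=-\dv(P\nabla\psi)-q\psi$$
on a ball of radius $O(L)$, where $P$ and $q$ have Lipschitz norm $O(L/\la)$. Cut $P$ and $q$ off so that they are supported in the double of this ball. Let $\Gamma$ be the real part of the outgoing fundamental solution of $\Delta+1$. By the Schauder estimates, the operator
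$$T\psi=\Gamma*\big(\dv(P\nabla\psi)+q\psi\big)$$
has norm $O(L^C/\la)$ on $C^{1,1/2}$ of the doubled ball. Applying $(1+T)^{-1}$ to $\cos x_1,\sin x_1,\dots,\sin x_n$ produces $n+1$ solutions. They are bounded in $C^{1,1/2}$, and their $1$-jets at the origin are within $o(1)$ of the standard basis of $\R^{n+1}$. A bounded linear combination of them has value $1$ and gradient $0$ at the origin. Undoing the dilation multiplies the $C^{1,1/2}$ norm by $O(\la^{3/2})$, and we obtain \eqref{psi}.
\end{proof}

We can now prove Theorem~\ref{main}. From here to the end of the section $\la$ is the actual frequency, $L=L(\la)$ and $r=L/\la$. Suppose that the conclusion of Theorem~\ref{doubling} holds with a sufficiently large $R$. By a covering argument, it is enough to prove \eqref{maina} and \eqref{mainb} for this value of $r$.

Given $x\in M$, work in a chart from a fixed finite atlas. Let $B\subset\R^{n+1}$ be a ball of radius $Cr$, centered at $(x,0)$, which contains $B(x,r)\times(-r,r)$. The function $w=e_\la e^{\la s}$ solves \eqref{div}. Since $\la r=L$, \eqref{dbl} gives
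\begin{equation}\label{wd}
\sup_{32B}|w|\le e^{CL}\sup_B|w|.
\end{equation}
The zero set of $w$ is $Z_\la\times\R$, and so, by the coarea inequality,
\begin{equation}\label{slice}
r\,|Z_\la\cap B(x,r)|\le C\,|\{w=0\}\cap B|.
\end{equation}

For part (a), let $A_0$ be the constant matrix $A(x)$. Then \eqref{close} holds with $N_1=\frac12\log\la$, and \eqref{wd} allows us to take $K=C\kappa(\la)$ in Proposition~\ref{near}. Combining that proposition with \eqref{slice}, we get
$$|Z_\la\cap B(x,r)|\le e^{C\kappa(\la)}(\log\la)\,r^{n-1}\le e^{C\kappa(\la)}\la r^n,$$
which is \eqref{maina}.

For part (b), let $J$ be as in \eqref{L}, so that $\kappa=\kappa(\la)=k_J$. The bumps of each generation have bounded overlap. Hence, for $1\le l\le\kappa$,
$$\|\varphi\|_{C^l}\le C_l\sum_i2^{i(l-k_i-1)}\le C_l\,2^{Jl},$$
where we have used that $k_i\ge l$ for $i\ge J$. By the chain rule, $\|A\|_{C^l}\le C_l'\,2^{Jl}$. The constants $C_l'$ depend on $g_0$ but not on the sequence $(k_i)$. The meaning of ``slowly enough'' in the theorem is that
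$$\max_{l\le k_J}C_l'\le2^J\quad\text{for all large }J.$$
Under this condition $\|A\|_{C^l}\le\la^{l/4}$ for $1\le l\le\kappa$.

Let $A_0$ be the Taylor polynomial of $A$ at $x$ of degree $\kappa-1$. On the complex ball in Proposition~\ref{near}, its terms of degree $l\ge1$ are bounded by $(C\la^{1/4}r)^l\le\la^{-l/2}$. Likewise, $|A-A_0|\le\la^{-\kappa/2}$ on $32B$. So \eqref{close} holds with $N_1=L/2$, and by \eqref{wd} we may now take $K$ to be a constant. This gives
$$|Z_\la\cap B(x,r)|\le CL\,r^{n-1}=C\la r^n,$$
which is \eqref{mainb}. Finally, the eigenfunctions of bounded frequency have nodal sets of bounded measure, by (T1) and (T2). Thus Theorem~\ref{main} will be proved once we have established the two propositions.

\section{Proof of Proposition~\ref{near}}

Fix $N_1$. For $N\ge1$, let $F(N)$ be the supremum of
$$(\rad B)^{1-m}\,|\{w=0\}\cap B|$$
over all $B$ and $A$ satisfying the hypotheses of the proposition, and all nonzero solutions $w$ in $32B$ satisfying \eqref{DN}. By (T2), $F(N)<\infty$. The hypotheses on $A$ and the property \eqref{DN} are inherited by every ball which is centered in $B$ and has at most half its radius. In view of (T1), it suffices to show that $F(KN_1)\le e^{CK}N_1$ for all $K\ge1$.

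Let $w$ be one of the solutions in the definition of $F(N)$, and let $Z=\{w=0\}\cap B$. We may assume that $Z\ne\emptyset$, that $\rad B=1$, and that $\sup_{4B}|w|=1$. Then $\|w\|_{C^{1,1/2}(3B)}\le C$. By \eqref{DN} we have $\sup_B|w|\ge e^{-2N}$, and since $w$ has a zero in $B$, also $\sup_B|\nabla w|\ge e^{-2N}/2$. Put
$$\Sigma=\{x\in B:\ |\nabla w(x)|\le\delta\},\qquad\delta=e^{-C_3N}.$$
If $C_3$ is a large enough constant, the inequality in (T4) with $\beta=4^{1-m}$ fails for this set. So $\Sigma$ can be covered by balls with $\sum r_\nu^{m-1}\le4^{1-m}$. After doubling the radii, we may assume that the balls are centered in $\Sigma$ and that $\sum r_\nu^{m-1}\le2^{1-m}$. In particular, every $r_\nu\le1/2$, and the definition of $F$ gives
\begin{equation}\label{absorb}
|Z\cap\Sigma|\le F(N)\sum r_\nu^{m-1}\le\tfrac12F(N).
\end{equation}
We shall estimate $|Z\setminus\Sigma|$ in two different ways.

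\smallskip
Suppose first that $N\le c_0N_1$, where $c_0>0$ is a small constant. Let $w_0$ solve $\dv(A_0\nabla w_0)=0$ in $3B$, with $w_0=w$ on the boundary. We have
$$\dv\big(A_0\nabla(w-w_0)\big)=\dv\big((A_0-A)\nabla w\big).$$
By \eqref{close} and the maximum principle \cite[Theorem 8.16]{GT}, it follows that
\begin{equation}\label{ww0}
\sup_{3B}|w-w_0|\le Ce^{-N_1}.
\end{equation}
Thus $\sup_{3B}|w_0|\le1$ and $\sup_B|w_0|\ge e^{-2N}/2$, and (T3) shows that $Z_0=\{w_0=0\}\cap2B$ satisfies $|Z_0|\le CN$.

The set $Z\setminus\Sigma$ is a $C^1$ hypersurface. It is the union of the sets $Z^l$, $1\le l\le m$, on which $|\partial_lw|\ge|\nabla w|/\sqrt m$. Let $x\in Z^l$, and consider the segment centered at $x$ which is parallel to the $l$th axis and has half-length $c\delta^2$. If $c$ is small, the H\"older bound for $\nabla w$ shows that $|\partial_lw|\ge\delta/(2\sqrt m)$ on this segment. So $x$ is the only zero of $w$ on it, and at the two endpoints $w$ has opposite signs and absolute value at least $c'\delta^3$. If $c_0$ is small, this exceeds the right side of \eqref{ww0}. The segment then contains a point of $Z_0$.

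Each point of a line parallel to the $l$th axis belongs to at most two of these segments. Such a line therefore contains at most twice as many points of $Z^l$ as of $Z_0$. Integrating over the lines and using the area formula, we get $|Z^l|\le C|Z_0|\le CN$. Together with \eqref{absorb}, this shows that $F(N)\le\frac12F(N)+CN$. Since $F(N)$ is finite, we conclude that
\begin{equation}\label{Fsmall}
F(c_0N_1)\le CN_1.
\end{equation}

Now suppose that $N=KN_1$, and let $q$ be a positive integer. If $x\in Z\setminus\Sigma$, the interior gradient estimate gives
$$\sup_{B(x,32^{-q})}|w|\ge c\,32^{-q}\delta,$$
where the ball is Euclidean. On the other hand, $|w|\le1$ on $B(x,1)$. So for one of the radii $s=32^{-1},\dots,32^{-q}$ we have
$$\sup_{B(x,32s)}|w|\le Ce^{C_3N/q}\sup_{B(x,s)}|w|.$$
By (T1), \eqref{DN} holds for the ball $B(x,s)$ with exponent $C(1+N/q)$, and hence it also holds for $B(x,32^{-q})$. If $q=\lceil C_4K\rceil$ with $C_4$ large, this exponent is at most $c_0N_1$.

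Cover $Z\setminus\Sigma$ by $O(32^{qm})$ balls of radius $32^{-q}$ centered at its points. By \eqref{Fsmall}, each of them contributes at most $CN_132^{-q(m-1)}$. Using \eqref{absorb} once more, we obtain
$$F(N)\le\tfrac12F(N)+C\,32^qN_1.$$
This gives $F(KN_1)\le e^{CK}N_1$, as required.\qed

\section{Proof of Proposition~\ref{gap}}

We return to the notation $\la=j^{1/n}$ of Section~2. The idea is that the sum of the first eigenvalues is almost concave as a function of each random variable, and that it bends sharply wherever a small gap can be opened. An almost concave bounded function cannot do this often.

Write $G=E_{j+1}-E_j$, and let $V$ be the span of $u_j$ and $u_{j+1}$. For $y\in Y$ put
$$b_y(f)=\int\chi_y\big((n-2)|\nabla f|_g^2-nE_jf^2\big)\,dV_g.$$
Let $\sigma_y$ be the difference between the maximum and the minimum of $b_y$ on the unit circle of $V$. We first show that a small gap can always be opened by one of the bumps.

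\begin{lemma}\label{split}
If $G\le\la^{-n}$, then $\sigma_y\ge c\rho^n$ for some $y\in Y$.
\end{lemma}

\begin{proof}
We have
$$(u_j^2-u_{j+1}^2)^2+(2u_ju_{j+1})^2=(u_j^2+u_{j+1}^2)^2.$$
So if $(f,h)$ is a suitable one of the orthonormal pairs $(u_j,u_{j+1})$ and $2^{-1/2}(u_j+u_{j+1},u_j-u_{j+1})$, then $H=f^2-h^2$ satisfies $\|H\|_2\ge c$. Also $\|H\|_1\le2$. Let
$$Q=(n-2)\big(|\nabla f|_g^2-|\nabla h|_g^2\big)-nE_jH,$$
so that $b_y(f)-b_y(h)=\int\chi_yQ\,dV_g$.

By \eqref{ell}, we have $\Delta_g(f^2)=2|\nabla f|_g^2-2E_jf^2+O(G\la^n)$, and similarly for $h$. Therefore
$$Q=\tfrac{n-2}2\Delta_gH-2E_jH+O(1).$$
Integrating against $H$ gives
$$-\int QH\,dV_g\ge2E_j\|H\|_2^2-C\ge c\la^2.$$
Hence $|Q(x_0)|\ge1$ at some point $x_0$. By \eqref{ell}, $\|Q\|_{C^{1/2}}\le C\la^{n+3}$, and by \eqref{par}, $\la^{n+3}\rho^{1/2}=O(\la^{-1})$. If $y\in Y$ is within distance $\rho$ of $x_0$, it follows that $Q$ has constant sign and $|Q|\ge1/2$ on $\supp\chi_y$. This proves the lemma.
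\end{proof}

Fix $y\in Y$, and freeze all the random variables except the coefficient $t$ of $\chi_y$. Let
$$\Phi(t)=E_0+E_1+\dots+E_j,$$
which we regard as defined for $|t|\le2a$. It is continuous, and $0\le\Phi\le C\la^{n+2}$.

Fix $t\in[-a,a]$, and let the eigenfunctions, the gap $G$ and the forms \eqref{forms} refer to this value. For a unit vector $f\in V$, consider the matrices $\mathbf D_\tau$ and $\mathbf I_\tau$ of the two forms in the basis $u_0,\dots,u_{j-1},f$. By Ky Fan's principle~\cite{Fan},
$$\Phi(t+\tau)\le\tr\big(\mathbf I_\tau^{-1}\mathbf D_\tau\big).$$
At $\tau=0$ the matrix $\mathbf I_\tau$ is the identity, and $\mathbf D_\tau$ is diagonal, with entries $E_0,\dots,E_{j-1}$ and $D_0(f,f)\in[E_j,E_j+G]$. The first two derivatives of $\mathbf I_\tau$ and $\mathbf D_\tau$ have operator norms $O(1)$ and $O(\la^2)$, respectively. Taylor's formula therefore gives, for $|\tau|\le a$,
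\begin{equation}\label{fan}
\Phi(t+\tau)\le\Phi(t)+C\big(D_0(f,f)-E_j\big)+\tau\big(T+b_y(f)\big)+C\la^{n+2}\tau^2,
\end{equation}
where $T$ does not depend on $f$ or $\tau$.

For $0<\delta\le a$ define
$$\Psi(t)=2\Phi(t)-\Phi(t+\delta)-\Phi(t-\delta)+2C\la^{n+2}\delta^2,$$
with the constant $C$ of \eqref{fan}. Taking $f=u_j$ and $\tau=\pm\delta$ in \eqref{fan} shows that $\Psi\ge0$. Next, take $f$ to minimize $b_y$ when $\tau=\delta$, and to maximize it when $\tau=-\delta$. This shows that
\begin{equation}\label{bend}
\Psi(t)\ge\delta\sigma_y-2CG.
\end{equation}
On the other hand, moving the second difference from $\Phi$ to the smooth density of $t$ gives
\begin{equation}\label{mean}
\int\Psi(t)\,a^{-1}p(t/a)\,dt\le C\la^{n+2}a^{-2}\delta^2.
\end{equation}

Let $\delta=C_5\e\rho^{-n}$, where $C_5$ is a large constant. We may assume that $\delta\le a$ and $\e\le\la^{-n}$, since otherwise the proposition is trivial by \eqref{par}. Where $G\le\e$ and $\sigma_y\ge c\rho^n$, \eqref{bend} gives $\Psi\ge c\delta\rho^n/2$. By \eqref{mean}, Markov's inequality and Fubini's theorem, we deduce that
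$$\Prob\big(G\le\e\ \text{ and }\ \sigma_y\ge c\rho^n\big)\le C\la^{n+2}a^{-2}\rho^{-n}\delta\le e^{CL}\e.$$
Summing over $y\in Y$ and using Lemma~\ref{split} completes the proof of Proposition~\ref{gap}.\qed

\end{document}
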